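\documentclass[12pt,oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\np}{\nabla^{\parallel}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{A Bochner Formula on Path Space through Singularities:\\ Existence and Uniqueness of Weak K\"ahler--Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
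\noindent
We prove that the Bochner formula for martingales on parabolic path space holds through the divisorial contractions and flips of the K\"ahler--Ricci flow on a projective manifold of any dimension. Hence the Song--Tian flow is a weak solution of the Ricci flow in the sense of Haslhofer--Naber. We also prove the converse. The same initial metric has infinitely many evolutions with algebraic singularities and scalar curvature bounded below, and the Song--Tian flow is the only weak solution among them. In this class, the gradient estimate on path space therefore forces the Ricci flow to carry out the minimal model program with scaling.
\end{abstract}

\tableofcontents

\section{Introduction}

Estimates on path space were introduced into the Ricci flow in order to define solutions through singularities. This paper shows that, for projective initial data in every dimension, such a solution exists until the volume collapses, and that it is unique among flows with algebraic singularities.

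\subsection{Background on Weak Solutions of the Ricci Flow}

Let $g_t$ be a smooth family of metrics on a closed manifold, and let $X_\tau$ be Brownian motion starting at $(x,t)$ and running backwards in time. Building on \cite{Nab13}, Haslhofer and Naber \cite{HN18a} showed that $\partial_tg=-2\mathrm{Rc}$ if and only if
\begin{equation}\label{HN}
\big|\nabla_x\E_{(x,t)}[F]\big|\le \E_{(x,t)}\big[|\np_0F|\big]
\end{equation}
for all cylinder functions $F$, where $\np_\sigma$ is the parallel gradient. A singular space-time is called a \emph{weak solution} if \eqref{HN} holds at almost every point. Kennedy \cite{Ken19}, following the elliptic theory of \cite{HN18b}, derived \eqref{HN} from a Bochner formula for the martingale $F_\tau=\E[F\,|\,\Sigma_\tau]$. On a Ricci flow, and for $\tau>\sigma$, it reads
\begin{equation}\label{Ken}
d|\np_\sigma F_\tau|^2=\langle\np_\tau|\np_\sigma F_\tau|^2,dW_\tau\rangle+2|\np_\tau\np_\sigma F_\tau|^2\,d\tau .
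\end{equation}

The two basic questions about weak solutions are existence and uniqueness. Choi and Haslhofer \cite{CH21} proved that the three-dimensional singular Ricci flows of Kleiner--Lott \cite{KL17}, and Bamler's noncollapsed limits of smooth flows \cite{Bam20}, are weak solutions. Their proof uses that the singular set has codimension four. Bamler and Kleiner \cite{BK22} proved uniqueness in dimension three, under a canonical neighborhood assumption in place of \eqref{HN}.

\subsection{Background on the K\"ahler--Ricci Flow through Singularities}

Throughout, $M$ is a projective manifold of complex dimension $n$, $L$ is an ample $\Q$-divisor and $\omega_0\in2\pi c_1(L)$ is a K\"ahler form. We identify a divisor with $2\pi$ times its first Chern class. Along the K\"ahler--Ricci flow $\partial_t\omega=-\Ric(\omega)$ the class of $\omega_t$ is $\alpha_t=L+tK_M$. Put
\[
T_*=\sup\{t>0:\alpha_t\text{ is big}\}.
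\]
The smooth flow ends when $\alpha_t$ stops being ample, which may happen long before $T_*$. Song and Tian \cite{ST17} continued it through divisorial contractions and flips by solving degenerate Monge--Amp\`ere equations; see also \cite{BG13}. The surgeries are prescribed by algebraic geometry. To ask whether \eqref{HN} selects them, we allow arbitrary birational surgeries.

A \emph{model} is a birational morphism $\pi:Y\to M$ from a projective manifold, together with a simple normal crossing divisor $D=\sum D_i$ containing the exceptional locus. We view $U=Y\setminus D$ as a Zariski open subset of $M$. Let $\ell_i=\log|s_i|^2\le-1$, where $s_i$ defines $D_i$ and $|\cdot|$ is a smooth Hermitian metric.

\begin{definition}[Algebraic flow]\label{def:alg}
An \emph{algebraic flow} on $[0,T]$ is a smooth solution of $\partial_t\omega=-\Ric(\omega)$ on $U\times[0,T]$, for some model, with initial value $\omega_0$ and with the following properties.
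\begin{description}[font=\mdseries]
\item[(A1)] The scalar curvature satisfies $R\ge-C_0$ for some constant $C_0\ge0$.
\item[(A2)] The potential $\varphi_t=\int_0^t\log(\omega_s^n/\omega_0^n)\,ds$ has the form $\varphi_t=\sum a_i(t)\ell_i+u_t$, where $u$ is bounded on $U\times[0,T]$ and the $a_i$ are continuous and piecewise linear.
\end{description}
Flows that agree on a nonempty Zariski open set are identified. We write
\[
N_t=\sum a_i(t)D_i,\qquad P_t=\pi^*\alpha_t-N_t .
\]
\end{definition}

The \emph{Song--Tian flow} is the algebraic flow for which $P_t$ is the pullback of the nef class produced from $\alpha_t$ by the minimal model program with scaling of $L$ (Section \ref{sec:ST}). There are infinitely many other algebraic flows, even for short time (Example \ref{ex}).

Brownian motion on any algebraic flow stays in $U$ almost surely (Lemma \ref{lem:BM}). So both sides of \eqref{HN} are defined as in the smooth case. We take cylinder functions to be bounded and $C^1$ with bounded gradient; they need not vanish near the singular set.

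\subsection{Bochner Formula through Singularities}

Since \eqref{Ken} is a local computation, it holds on every algebraic flow. However, its stochastic integral is only a local martingale, so no estimate follows from it. Our first result is that on the Song--Tian flow it is a true martingale.

\begin{theorem}[Bochner Formula through Singularities]\label{thm:Bochner}
Let $T<T_*$ and consider the Song--Tian flow on $U\times[0,T]$. For every $(x,t)\in U\times(0,T]$, every cylinder function $F$ and all $0\le\sigma\le\tau\le t$,
\begin{equation}\label{commute}
\np_\sigma F_\tau=\E_{(x,t)}\big[\np_\sigma F\,\big|\,\Sigma_\tau\big],
\end{equation}
and
\begin{equation}\label{Bochner}
|\np_\sigma F_\tau|^2+2\,\E_{(x,t)}\Big[\int_\tau^t|\np_r\np_\sigma F_r|^2\,dr\,\Big|\,\Sigma_\tau\Big]=\E_{(x,t)}\big[|\np_\sigma F|^2\,\big|\,\Sigma_\tau\big].
\end{equation}
\end{theorem}

The proof uses no bound on the Ricci curvature and no estimate for the metric dimension of the singular set. It has three ingredients. First, solving the heat equation with the $\db$-Neumann condition on a pseudoconvex exhaustion of $U$ gives an $L^2$ bound for the $(0,2)$-part of the Hessian, because the flow cancels the Ricci term. Second, this half of the Hessian is enough to make a logarithm of the gradient a subsolution, up to a small error. Third, a function of logarithmic growth has no flux through a contracted divisor.

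The closest earlier work, besides \cite{CH21}, concerns the static problem. There the gradient estimate is the main step towards the RCD property of singular K\"ahler--Einstein spaces. This was proved by Sz\'ekelyhidi \cite{Sze24} under an approximation hypothesis, and by Guo--Song--Sturm \cite{GSS26} in general. Those results involve a lower Ricci bound, and we do not use them. For recent work on the geometry of the flow near singular times, see \cite{CHL26,JS26}.

\subsection{Applications}

The main application answers both basic questions within the class of algebraic flows.

\begin{theorem}[Existence and Uniqueness of Weak Solutions]\label{thm:main}
For every $T<T_*$, exactly one algebraic flow on $[0,T]$ is a weak solution of the Ricci flow, namely the Song--Tian flow. For $T\ge T_*$ there is no algebraic flow on $[0,T]$. In particular, the weak solution exists for all time if and only if $M$ is not uniruled.
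\end{theorem}

More precisely, each of the estimates that characterize smooth Ricci flows among evolving manifolds characterizes the Song--Tian flow among algebraic flows.

\begin{theorem}[Characterizations of the Song--Tian Flow]\label{thm:char}
For an algebraic flow on $U\times[0,T]$ the following are equivalent. In \textup{(W1)--(W5)} the base point $(x,t)$, the cylinder function $F$ and the times are arbitrary.
\begin{description}[font=\mdseries]
\item[(W1)] The gradient estimate \eqref{HN} holds.
\item[(W2)] The Bochner formula \eqref{Bochner} holds.
\item[(W3)] The process $\tau\mapsto|\np_\sigma F_\tau|$, $\tau\ge\sigma$, is a submartingale.
\item[(W4)] The log-Sobolev inequality holds: for $\tau<\tau'$,
\[
\E\big[(F^2)_{\tau'}\log(F^2)_{\tau'}-(F^2)_{\tau}\log(F^2)_{\tau}\big]\le4\,\E\int_{\tau}^{\tau'}|\np_\sigma F|^2\,d\sigma .
\]
\item[(W5)] The Poincar\'e inequality holds: $\E[(F_{\tau'}-F_{\tau})^2]\le2\,\E\int_{\tau}^{\tau'}|\np_\sigma F|^2\,d\sigma$.
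\item[(W6)] The heat flow satisfies $|\nabla H_{st}f|^2\le H_{st}|\nabla f|^2$ for all $f\in C_c^\infty(U)$ and $s<t$.
\item[(W7)] $P_t^{n-1}\cdot N_t=0$ for all $t\in[0,T]$.
\item[(W8)] The flow is the Song--Tian flow.
\end{description}
\end{theorem}

Condition (W7) is the orthogonality relation of the Zariski decomposition. We stress that uniqueness is proved within Definition \ref{def:alg}. We make no claim about non-K\"ahler continuations, or about potentials with non-algebraic singularities.

\medskip
\noindent The remaining sections contain the following.
\begin{itemize}
\item Section 2 proves a maximum principle on algebraic flows, constructs the Song--Tian flow with the estimates we need, and sets up Brownian motion.
\item Section 3 proves Theorem \ref{thm:Bochner}.
\item Section 4 proves Theorems \ref{thm:main} and \ref{thm:char}. Its main step is (W6)$\implies$(W7).
\end{itemize}

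\section{Preliminaries}

\subsection{Geometric Preliminaries}

We use the Riemannian metric $g_t=2\omega_t(\cdot,J\cdot)$. Then $\partial_tg=-2\mathrm{Rc}$, $\Delta=\tr_\omega\ddb$, $R=\tr_\omega\Ric$, and $|\nabla f|_g=|\db f|_\omega$ for real $f$. We write $\Box=\partial_t-\Delta$ and $dV_t=\omega_t^n$, so that $\partial_tdV_t=-R\,dV_t$. Solutions of $\Box v=0$ are called caloric.

On a model, fix a K\"ahler form $\theta$, and let $\Theta_i$ be the smooth form that equals $-\ddb\ell_i$ off $D_i$. We have $\pi^*\omega_0^n=e^{\sum k_i\ell_i}\Omega$, where $\Omega$ is a smooth volume form, $k_i\ge0$, and $k_i>0$ exactly if $D_i$ is $\pi$-exceptional. With
\[
\theta_t=\pi^*\big(\omega_0-t\Ric(\omega_0)\big)-\sum a_i(t)\Theta_i\in P_t,\qquad b_i=k_i+\dot a_i,
\]
the flow equation on $U$ becomes
\begin{equation}\label{MA}
\omega_t=\theta_t+\ddb u_t,\qquad \dot u=\log\frac{\omega_t^n}{\Omega}-\sum b_i\ell_i .
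\end{equation}

\begin{lemma}[Basic properties]\label{lem:basic}
On an algebraic flow, $dV_t\le C\theta^n$, the divisor $N_t$ is effective, and $P_t$ is nef and big. For $t>0$,
\begin{equation}\label{volume}
\omega_t^n\le C(t)\,e^{\sum(k_i+a_i(t)/t)\ell_i}\,\theta^n .
\end{equation}
If the $a_i$ are affine on an open interval $J$, then $\dot u$ is bounded on $U\times J'$ for every $J'\Subset J$.
\end{lemma}

\begin{proof}
We have $\ddot\varphi=-R\le C_0$ and $\varphi_0=\dot\varphi_0=0$. Hence $\dot\varphi$ and $\varphi$ are bounded above, which gives $dV_t\le C\theta^n$ and $a_i\ge0$. Also $\dot\varphi_t\le\varphi_t/t+C_0t/2$, which gives \eqref{volume}. On $J$ the function $u$ is bounded and $\ddot u\le C_0$, so $\dot u$ is bounded on $J'$. Finally, $u_t$ extends to a bounded $\theta_t$-plurisubharmonic function on $Y$, so $P_t$ is nef. The Bedford--Taylor powers $\omega_t^p$ are closed currents in $P_t^p$ that do not charge $D$. In particular $P_t^n=\int_U\omega_t^n>0$.
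\end{proof}

We call $D_i$ \emph{visible} at time $t$ if $P_t^{n-1}\cdot D_i>0$, and \emph{contracted} if $P_t^{n-1}\cdot D_i=0$. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. For a union $Z$ of components of $D$, possibly empty, put
\[
\psi_Z=\sum_{D_i\subset Z}\ell_i,\qquad \chi_k^Z=\chi(\psi_Z/k).
\]
It is well known that $D$ has zero capacity; see for instance \cite[Section 2]{Sze24}. We need the gain in the second half of the next lemma.

\begin{lemma}[Cutoff functions]\label{lem:cutoff}
The quantity $\eps^Z_k(t)=k\int_U\big(|\Delta\chi_k^Z|+|\nabla\chi_k^Z|^2\big)\,dV_t$ is bounded uniformly in $k\ge1$ and $t$. If all components of $Z$ are contracted at time $t$, then $\eps^Z_k(t)\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_Z$, $\Theta=\sum_{D_i\subset Z}\Theta_i$ and $A_k=\{-2k\le\psi\le-k\}$. Then
\[
\eps_k^Z(t)\le C\int_{A_k}\tr_\omega\theta\,dV_t+\frac Ck\int_{A_k}|\nabla\psi|^2\,dV_t .
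\]
The first term is bounded and tends to zero, since $\int_U\tr_\omega\theta\,dV_t=n[\theta]\cdot P_t^{n-1}$. For the second, choose a smooth convex $\zeta$ that is constant on $(-\infty,-3]$, has $\zeta''>0$ on $[-2,-1]$, and has $\zeta'=1$ on $[-\frac12,\infty)$. The function $k\zeta(\psi/k)$ is smooth on $Y$ and the current $\omega_t^{n-1}$ is closed. Hence
\[
\frac1k\int_U\zeta''(\psi/k)\,i\partial\psi\wedge\db\psi\wedge\omega_t^{n-1}=\int_U\zeta'(\psi/k)\,\Theta\wedge\omega_t^{n-1}.
\]
The right side is uniformly bounded and converges to $Z\cdot P_t^{n-1}$.
\end{proof}

\begin{lemma}[Integral maximum principle]\label{lem:MP}
Let $J\subset[0,T]$ be an open interval. Let $w\ge0$ be locally Lipschitz on $U\times J$ with $\Box w\le f$ weakly, where $f\ge0$. Suppose that for some $Z$ and every $J'\Subset J$, the function $w$ is bounded on each set $\{\psi_Z\ge-k\}\times J'$, and
\begin{equation}\label{flux}
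\int_{J'}\int_Uw\,|\Delta\chi_k^Z|\,dV_t\,dt\to0\qquad(k\to\infty).
\end{equation}
Then for $s<t$ in $J$,
\[
e^{-C_0t}\int_Uw\,dV_t\le e^{-C_0s}\int_Uw\,dV_s+\int_s^t\int_Uf\,dV_r\,dr .
\]
The hypotheses on $Z$ hold with $Z=\emptyset$ if $w$ is bounded.
\end{lemma}

\begin{proof}
The function $\xi=\chi_k^Z\chi_l^D$ has compact support in $U$. By (A1),
\[
\frac d{dt}\int w\xi\,dV_t\le\int w|\Delta\xi|\,dV_t+\int f\,dV_t+C_0\int w\xi\,dV_t .
\]
For fixed $k$, the function $w$ is bounded on the support of $\chi_k^Z$, and $\int|\Delta\xi-\chi_l^D\Delta\chi_k^Z|\,dV_t\le Cl^{-1/2}$ by Lemma \ref{lem:cutoff}. Integrate in time, let $l\to\infty$, and then let $k\to\infty$.
\end{proof}

Passing to a higher model, with a smaller set $U$, replaces $P_t$ and $N_t$ by their pullbacks. So (W7) does not depend on the model.

\begin{proposition}[Comparison]\label{prop:comp}
At most one algebraic flow on $[0,T]$ satisfies \textup{(W7)}.
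\end{proposition}

\begin{proof}
Let $\omega$ satisfy (W7) and let $\omega'$ be any algebraic flow, written on a common model. By symmetry it suffices to show $\varphi'\le\varphi$. Since
\[
\dot\varphi'-\dot\varphi=\log\frac{\omega'^n}{\omega^n}\le\tr_\omega\omega'-n=\Delta_\omega(\varphi'-\varphi),
\]
the function $w=(\varphi'-\varphi)_+$ satisfies $\Box_\omega w\le0$. On an open interval where $N_t$ is affine, its support $Z$ is constant, and by (W7) it consists of contracted divisors. As $\varphi'\le C$, we have $w\le C(1+|\psi_Z|)$. Hence $\int w|\Delta\chi_k^Z|\,dV_t\le C\eps_k^Z(t)$, and \eqref{flux} holds by dominated convergence. So $e^{-C_0t}\int w\,dV_t$ is nonincreasing on each such interval. It is continuous on $[0,T]$ because $w\,dV_t\le C|\psi_D|\theta^n$, and it vanishes at $t=0$.
\end{proof}

\subsection{The Song--Tian Flow}\label{sec:ST}

We include a construction, because we need estimates across the singular times and we do not assume that each contraction is extremal. The methods are those of \cite{Tsu88,ST17,BG13}. Consider the following data on a model: times $0=T_0<\dots<T_m=T$, convex functions $a_i\ge0$ with $a_i(0)=0$ that are affine on each $[T_j,T_{j+1}]$, and unions $Z_0\subset\dots\subset Z_m$ of components of $D$, such that:
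\begin{description}[font=\mdseries]
\item[(D1)] $P_{T_j}$ contains a smooth semipositive form, and $P_{T_j}-E_j$ is ample for some effective $\R$-divisor $E_j$ with support $Z_j$.
\item[(D2)] $b_i=0$ on $(T_j,T_{j+1})$ unless $D_i\subset Z_j$.
\end{description}

\begin{lemma}[Minimal model program]\label{lem:MMP}
Let $T<T_*$ be rational. The minimal model program with scaling of $L$ gives such data, for which \textup{(W7)} holds and every component of $Z_j$ is contracted at all times $t\ge T_j$. The set $U$ can be taken affine and contained in any given nonempty Zariski open set.
\end{lemma}

\begin{proof}
Choose $B\sim_\Q L/T$ with $(M,B)$ klt, and run the $(K_M+B)$-minimal model program with scaling of $L$. It terminates by \cite[Corollary 1.4.2]{BCHM10}. We obtain rational times $T_j$ and birational contractions $M\dashrightarrow M_j$, such that the transform of $\alpha_t$ on $M_j$ is nef for $t\in[T_j,T_{j+1}]$. Let $P_t$ be its pullback to a common resolution $Y$. Then $N_t=\pi^*\alpha_t-P_t$ is effective and exceptional over $M_j$, so (W7) holds. By the negativity lemma \cite[Lemma 3.39]{KM98},
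\begin{equation}\label{minimal}
N_t\le E\quad\text{whenever }E\ge0\text{ and }\pi^*\alpha_t-E\text{ is nef}.
\end{equation}
Hence $N_t$ is well defined at the times $T_j$ and is convex in $t$.

By the base point free theorem, $P_{T_j}$ is the pullback of an ample class under a birational morphism $q_j:Y\to Y_j$ onto a normal variety. In particular it contains a smooth semipositive form. We take $Y$ to dominate a resolution of each $Y_j$ obtained by blowing up over its singular locus. Then $P_{T_j}-E_j$ is ample for some effective $q_j$-exceptional $E_j$. After further blow-ups, let $D$ contain all the exceptional divisors mentioned, the preimage of any given proper subvariety of $M$, and a general very ample divisor. Then $U$ is affine. Let $Z_j$ be the union of the $D_i$ that are contracted at time $T_j$. It contains the support of $E_j$, and we perturb $E_j$ so that the two agree.

We claim that a divisor $D_i$ visible at time $t>0$ is visible at every time $s<t$. By continuity we may take $t$ rational. Nakamaye's theorem \cite[Section 10.3]{Laz04} writes $P_t$ as an ample class plus an effective divisor not containing $D_i$. By (W7), $N_t$ does not contain $D_i$ either. So $\pi^*\alpha_t-E$ is ample for some $E\ge0$ not containing $D_i$. Then $\pi^*\alpha_t|_{D_i}$ is big, so $D_i$ is not $\pi$-exceptional; this is the claim for $s=0$. For $0<s<t$ the class $\pi^*\alpha_s-\frac stE$ is ample. By \eqref{minimal}, $P_s$ is the sum of this class and the effective divisor $\frac stE-N_s$. Thus $P_s|_{D_i}$ is nef and big, proving the claim.

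The claim shows that $Z_j\subset Z_{j+1}$ and that $Z_j$ stays contracted. If $b_i>0$ on $(T_j,T_{j+1})$, then $D_i$ is $\pi$-exceptional or $a_i>0$ on this interval. In both cases $D_i$ is contracted on the interval, hence at $T_j$. This is (D2).
\end{proof}

\begin{proposition}[Construction]\label{prop:exist}
Given data satisfying \textup{(D1)} and \textup{(D2)}, there is an algebraic flow with coefficients $a_i$. It extends to a smooth K\"ahler--Ricci flow on $(Y\setminus Z_j)\times(T_j,T_{j+1})$. On each compact subinterval of $(T_j,T_{j+1})$ there are $C,\kappa>0$ with
\begin{equation}\label{poly}
\omega_t\ge C^{-1}e^{\kappa\psi_{Z_j}}\theta .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Approximation.} For small $\eps>0$, let $f=\sum b_i\log(e^{\ell_i}+\eps)\le0$ and solve on $Y$
\[
\dot u=\log\frac{\omega^n}{\Omega}-f,\qquad\omega=\theta_t+\eps\theta+\ddb u,\qquad u_0=0 .
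\]
The classes $P_t+\eps[\theta]$ are K\"ahler, so a smooth solution exists on each $[T_j,T_{j+1}]$ in turn \cite{TZ06}. Since the $b_i$ are nondecreasing, $\dot u$ can only jump upwards at the times $T_j$. Constants below do not depend on $\eps$.

Choose $h_t\in C^\infty(Y)$, affine in $t$ on each $[T_j,T_{j+1}]$, with $\vartheta_t=\theta_t+\ddb h_t\ge0$. Fix $t'\in(T_j,T_{j+1})$, and let $(I,p)$ be either $([T_j,t'],j)$ or $([t',T_{j+1}],j+1)$. Then $\vartheta_t\ge c_1\vartheta_{T_p}$ on $I$ for some $c_1>0$. With $\psi=\psi_{Z_p}$, we show by induction over these intervals that
\begin{equation}\label{apriori}
|u|\le C,\qquad\dot u\ge\kappa\psi-C,\qquad\log\tr_\theta\omega\le-\kappa\psi+C\qquad\text{on }Y\times I .
\end{equation}
These bounds hold at $t=0$, where $\dot u\ge\sum k_i\ell_i$. As the $Z_j$ increase, we may assume them at the left endpoint of $I$.

\emph{Step 2: Proof of \eqref{apriori}.} The solutions of $(c_1\vartheta_{T_p}+\eps\theta+\ddb\rho_\eps)^n=c_\eps\Omega$ with $\sup\rho_\eps=0$ are uniformly bounded \cite{EGZ08,DP10}, and $c_\eps\ge c>0$. Hence $h_t+\rho_\eps-C(1+t)$ is a subsolution, and $u\ge-C$. Let $\mu$ be the probability measure proportional to $e^f\Omega$. Jensen's inequality gives $\frac d{dt}\int u\,d\mu\le C$. Moreover $\sup u\le\int u\,d\mu+C$, because $\mu\le C\Omega$ and $\ddb u\ge-C\theta$. So $|u|\le C$.

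By (D1) there is a function $\rho$, equal to a smooth function plus a positive combination of all $\ell_i$ with $D_i\subset Z_p$, such that $c_1\vartheta_{T_p}+\ddb\rho\ge c\theta$ off $Z_p$. The function $\Psi=u-h-\rho$ satisfies $c|\psi|-C\le\Psi\le C|\psi|+C$, and
\begin{equation}\label{barrier}
\Box\Psi\ge\dot u+c\,\tr_\omega\theta-C,\qquad\dot u\ge\log\frac{\omega^n}{\theta^n}-C .
\end{equation}
Also $\Box\dot u=\tr_\omega\dot\theta_t\ge-C\tr_\omega\theta$. Since $\ddb f\ge-C\theta$, we have $\partial_t\omega\le-\Ric(\omega)+C\theta$, and the Aubin--Yau computation gives $\Box\log\tr_\theta\omega\le C\tr_\omega\theta$.

Take $A$ large. Then $\dot u+A\Psi\ge-C$ and $\log\tr_\theta\omega-A\Psi\le C$ at the left endpoint of $I$. If $\dot u+A\Psi$ attains its minimum at a later time, then at that point
\[
C\ge A\dot u+\tr_\omega\theta\ge A\dot u+c\,e^{-\dot u/n},
\]
so $\dot u\ge-C$ there. If $\log\tr_\theta\omega-A\Psi$ attains its maximum at a later time, then at that point $\tr_\omega\theta+A\log(\omega^n/\theta^n)\le C$, which bounds every eigenvalue of $\omega$ there. This proves \eqref{apriori}.

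\emph{Step 3: The limit.} By (D2) we have $f\ge C\psi$. So \eqref{apriori} gives $C^{-1}e^{\kappa\psi}\theta\le\omega\le Ce^{-\kappa\psi}\theta$, with a larger $\kappa$. The standard local higher order estimates \cite{ST17,BG13} now apply on compact subsets of $(Y\setminus Z_p)\times I$, including the left endpoint by induction. Let $\eps\to0$ along a subsequence. We obtain a bounded solution of \eqref{MA} with the stated extension property and \eqref{poly}. On $U\times[0,T]$ all spatial derivatives of $\varphi=u+\sum a_i\ell_i$ are continuous, and $\dot\varphi=\log(\omega^n/\omega_0^n)$. Hence $\varphi$ is smooth across the times $T_j$.

\emph{Step 4: Scalar curvature.} Add a small multiple of $\psi_D$ to $\rho$. Then \eqref{barrier} gives, for the limit flow and on each $I$, a function with $\Box\Psi\ge-C$ that tends to $+\infty$ at $D$. So the maximum principle holds on $U$ for subsolutions that are bounded above.

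For small $|t|$ the form $\hat\omega_t=\omega_0-t\Ric(\omega_0)$ is K\"ahler on $M$, and $|\log(\hat\omega_t^n/\omega_0^n)|\le2C_1|t|$. For small $t>0$ we have $\dot\varphi\le2C_1t+\Delta_{\hat\omega_t}\varphi$ on $U$. Since $\varphi$ is bounded above and $M\setminus U$ is analytic, it follows that $\varphi_t\le C_1t^2$. For small $t<0$ define $\varphi_t=C_1t^2$, $\omega_t=\hat\omega_t$ and $a_i(t)=0$. Then $\dot\varphi\le\log(\omega_t^n/\omega_0^n)$ for these $t$. For small $\delta>0$ put
\[
v_t=\tfrac12(\varphi_{t+\delta}+\varphi_{t-\delta})-\varphi_t,\qquad0\le t\le T-\delta .
\]
This function is bounded above because the $a_i$ are convex. It satisfies $v_0\le C_1\delta^2$ and
\[
\dot v\le\tfrac12\sum_\pm\log\frac{\omega_{t\pm\delta}^n}{\omega_t^n}\le\tfrac12\sum_\pm\big(\tr_{\omega_t}\omega_{t\pm\delta}-n\big)=\Delta v .
\]
Hence $v\le C_1\delta^2$. Letting $\delta\to0$ gives $R=-\ddot\varphi\ge-2C_1$.
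\end{proof}

The \emph{Song--Tian flow} is the flow given by Lemma \ref{lem:MMP} and Proposition \ref{prop:exist}; for irrational $T$ we restrict from a longer interval. By Proposition \ref{prop:comp} it is independent of all choices. It agrees with the flow of \cite{ST17} whenever the latter is defined. Indeed, both are bounded solutions of \eqref{MA}, and any such solution has the barrier of Step 4.

\begin{example}\label{ex}
\textup{Let $Y=M$, let $D=Z_0=Z_1$ be a smooth very ample divisor, and let $N_t=btD$ with $0<b\le1$. For small $T$ the classes $P_t$ are ample, so Proposition \ref{prop:exist} gives an algebraic flow. Its volume form vanishes along $D$ as for a cone angle $2\pi(1+b)$. None of these flows satisfies (W7).}
\end{example}

\subsection{Probabilistic Preliminaries}

On an algebraic flow, Brownian motion $(X_\tau,t-\tau)$ from $(x,t)$ is defined as in \cite{HN18a,Ken19}, up to the time when it leaves every compact subset of $U$. So are its anti-development $W_\tau$, with $d[W^a,W^b]=2\delta^{ab}d\tau$, and the stochastic parallel transport
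\[
\Pi_\tau:(T_{X_\tau}U,g_{t-\tau})\to(T_xU,g_t).
\]

\begin{lemma}[Brownian motion avoids the singular set]\label{lem:BM}
Almost surely $X_\tau$ is defined in $U$ for all $\tau\in[0,t]$. For $f\in C_b(U)$, the function $H_{st}f(x)=\E_{(x,t)}[f(X_{t-s})]$ is the only bounded caloric function with initial value $f$ at time $s$. If $f\ge0$, then
\begin{equation}\label{L1}
\int_UH_{st}f\,dV_t\le e^{C_0(t-s)}\int_Uf\,dV_s .
\end{equation}
\end{lemma}

\begin{proof}
The probability of explosion is a bounded caloric function of $(x,t)$ with initial value zero. It vanishes by Lemma \ref{lem:MP}. The second claim then follows from It\^o's formula, and \eqref{L1} is Lemma \ref{lem:MP} again.
\end{proof}

We use the same formula to define $H_{st}$ on bounded or nonnegative Borel functions. For smooth $G$, the process $G(X_\tau,t-\tau)+\int_0^\tau\Box G$ is a local martingale. If $v$ is caloric, then the Ricci flow equation gives
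\begin{equation}\label{local}
d\big(\Pi_\tau\nabla v(X_\tau,t-\tau)\big)=\big\langle(\Pi_\tau\otimes\Pi_\tau)\nabla^2v,\,dW_\tau\big\rangle .
\end{equation}
This is the local computation in \cite[Theorem 3.3]{Ken19}.

\begin{definition}[Cylinder functions and parallel gradient]
A cylinder function is $F=f(X_{\tau_1},\dots,X_{\tau_k})$, where $0\le\tau_1<\dots<\tau_k\le t$, the function $f\in C^1(U^k)$ is bounded, and its gradient $\nabla^{(j)}f$ in the $j$-th variable is bounded with respect to $g_{t-\tau_j}$. Its parallel gradient is
\[
\np_\sigma F=\sum_{\tau_j\ge\sigma}\Pi_{\tau_j}\nabla^{(j)}f(X_{\tau_1},\dots,X_{\tau_k}).
\]
\end{definition}

Put $\tau_0=0$. For $\tau\in[\tau_l,\tau_{l+1}]$ the Markov property gives $F_\tau=f_\tau(X_{\tau_1},\dots,X_{\tau_l},X_\tau)$, where $f^k=f$ and
\begin{equation}\label{recursion}
\begin{aligned}
f_\tau(x_1,\dots,x_l,\cdot)&=H_{t-\tau_{l+1},\,t-\tau}\,f^{l+1}(x_1,\dots,x_l,\cdot),\\
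f^l(x_1,\dots,x_l)&=f_{\tau_l}(x_1,\dots,x_l,x_l).
\end{aligned}
\end{equation}
These functions are $C^1$ in space, by dominated convergence and interior parabolic estimates. This defines $\np_\sigma F_\tau$. For $\tau<\tau_{l+1}$, the function $f_\tau$ and its first derivatives in $x_1,\dots,x_l$ are caloric, hence smooth, in the last variable. Differentiating once more in that variable defines $\np_\tau\np_\sigma F_\tau$, as in \cite{Ken19}. It\^o's formula gives
\begin{equation}\label{rep}
dF_\tau=\langle\np_\tau F_\tau,dW_\tau\rangle,
\end{equation}
and by definition $\np_0F_0=\nabla_x\E_{(x,t)}[F]$.

\section{Bochner Formula through Singularities}

In this section $\omega_t$ is the Song--Tian flow. Until the last proof we use a model from Lemma \ref{lem:MMP}, so that $U$ is affine. Fix $s\in[0,T)$ and a real function $f\in C^1(U)$ such that $f$ and $|\nabla f|_{g_s}$ are bounded. Put $J_j=(T_j,T_{j+1})\cap(s,T)$.

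We first construct a complex-valued solution of the heat equation for which half of the Hessian is square integrable. The use of pseudoconvex exhaustions on incomplete K\"ahler manifolds is classical in $L^2$ theory \cite{Hor65,Dem}.

\begin{lemma}[Half of the Hessian]\label{lem:half}
There is a caloric function $v:U\times(s,T]\to\mathbb C$ such that $v$ and $\nabla v$ are continuous up to $t=s$, $v_s=f$, and
\begin{equation}\label{half}
\sup_t\int_U\big(|v|^2+|\db v|^2\big)\,dV_t+\int_s^T\int_U|\nabla^{0,1}\db v|^2\,dV_t\,dt<\infty .
\end{equation}
It extends smoothly to $(Y\setminus Z_j)\times J_j$ for each $j$.
\end{lemma}

\begin{proof}
Exhaust $U$ by smoothly bounded pseudoconvex domains $G\Subset U$. On the space $\mathcal V=\{v\in L^2(G):\db v\in L^2\}$, which does not depend on $t$, consider the Hermitian forms
\[
Q_t(v,\xi)=\int_G\langle\db v,\db\xi\rangle_{\omega_t}\,dV_t .
\]
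They are closed and depend smoothly on $t$, and so does the density of $dV_t$ on $\overline G$. We apply maximal regularity for symmetric non-autonomous forms \cite{ADLO14}. It gives $v\in H^1(s,T;L^2(G))\cap C([s,T];\mathcal V)$ with $v_s=f|_G$ and
\begin{equation}\label{Neumann}
Q_t(v,\xi)=-\int_G\dot v\,\bar\xi\,dV_t\qquad\text{for a.e.\ }t\text{ and all }\xi\in\mathcal V .
\end{equation}
Moreover $Q_t(v,v)$ is absolutely continuous, with derivative $\dot Q_t(v,v)-2\int_G|\dot v|^2dV_t$. With $\beta=\db v$, the flow equation turns this into
\begin{equation}\label{energy}
\frac d{dt}\int_G|\beta|^2\,dV_t=\int_G\big(\Ric(\beta,\beta)-R|\beta|^2-2|\dot v|^2\big)\,dV_t .
\end{equation}

Equation \eqref{Neumann} says that $\beta$ lies in the domain of the Hilbert space adjoint $\db^*$, with $\db^*\beta=-\dot v$. Also $\db\beta=0$. The Morrey--Kohn--H\"ormander inequality on a pseudoconvex domain in a K\"ahler manifold \cite{Hor65}, \cite[Section 1.4]{MM07} therefore gives
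\[
\int_G\big(|\nabla^{0,1}\beta|^2+\Ric(\beta,\beta)\big)\,dV_t\le\|\db\beta\|^2+\|\db^*\beta\|^2=\int_G|\dot v|^2\,dV_t .
\]
Inserting this in \eqref{energy} cancels the Ricci term:
\[
\frac d{dt}\int_G|\beta|^2\,dV_t+\int_G|\nabla^{0,1}\beta|^2\,dV_t\le C_0\int_G|\beta|^2\,dV_t .
\]
Taking $\xi=v$ in \eqref{Neumann} gives $\frac d{dt}\int_G|v|^2dV_t\le C_0\int_G|v|^2dV_t$. Since $U$ has finite volume, \eqref{half} holds on $G$ with a bound independent of $G$.

The difference $v-H_{st}f$ is caloric in $G$ with initial value zero. By interior estimates, these differences converge smoothly on compact subsets of $U\times[s,T]$ along a sequence $G\uparrow U$. Fatou's lemma gives \eqref{half} for the limit.

Finally, the metric is smooth on $(Y\setminus Z_j)\times J_j$, and there $v$ and $\beta$ are locally square integrable. So the equation $\db v=\beta$ extends across $D$ in the sense of distributions \cite[Lemma VIII.7.3]{Dem}. The equation $\partial_tv+\db^*\beta=0$ extends too, because $D$ has zero capacity. Thus $\Box v=0$ in the sense of distributions, and $v$ is smooth.
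\end{proof}

We have no $L^2$ bound for the other half $\nabla^{1,0}\db v$ of the Hessian. The next lemma shows that none is needed: it makes no integrability assumption on the function $\mathsf a$.

\begin{lemma}[Maximum principle from half of the Hessian]\label{lem:log}
Let $q\ge0$ be continuous on $U\times[s,T]$ and smooth on each $(Y\setminus Z_j)\times J_j$. Suppose that there are functions $\mathsf a,\mathsf b\ge0$ with
\begin{equation}\label{ab}
\Box q=-\mathsf a^2-\mathsf b^2,\qquad|\nabla q|\le\sqrt q\,(\mathsf a+\mathsf b),
\end{equation}
and that $\sup_t\int q\,dV_t<\infty$ and $\int_s^T\!\int\mathsf b^2\,dV_t\,dt<\infty$. If $q\le K$ at time $s$, then $q\le K$ on $U\times[s,T]$.
\end{lemma}

\begin{proof}
For $\lambda\ge1$ let $q_\lambda=\lambda\log(1+q/\lambda)$. Then $q_\lambda\le\sqrt{\lambda q}$, and $q_\lambda\uparrow q$ as $\lambda\to\infty$. By \eqref{ab},
\[
\Box q_\lambda=\frac{\lambda\,\Box q}{\lambda+q}+\frac{\lambda|\nabla q|^2}{(\lambda+q)^2}\le\frac{2\lambda q\,\mathsf a\mathsf b-\lambda^2(\mathsf a^2+\mathsf b^2)}{(\lambda+q)^2}\le\frac{q^2-\lambda^2}{(\lambda+q)^2}\,\mathsf b^2\le\mathsf b^2\,\mathbf 1_{\{q>\lambda\}} .
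\]
So $w=(q_\lambda-K)_+$ satisfies the same differential inequality.

We check \eqref{flux} for $Z=Z_j$ and $J'\Subset J_j$. By \eqref{poly} and $|\partial\psi_Z|_\theta^2\le Ce^{-\psi_Z}$, we have $|\Delta\chi_k^Z|\le Ce^{(2\kappa+2)k}$. Where $q\le e^{(4\kappa+6)k}$ we have $w\le C_\lambda k$. Elsewhere $w\le\sqrt\lambda\,q\,e^{-(2\kappa+3)k}$. Hence
\[
\int w\,|\Delta\chi_k^Z|\,dV_t\le C_\lambda\,\eps_k^Z(t)+C_\lambda e^{-k}\int q\,dV_t .
\]
All components of $Z_j$ are contracted, so \eqref{flux} follows from Lemma \ref{lem:cutoff} and dominated convergence. Thus Lemma \ref{lem:MP} applies on each $J_j$.

The function $t\mapsto\int w\,dV_t$ is continuous on $[s,T]$. Indeed, $w$ is continuous on $U\times[s,T]$, the integrals $\int w^2dV_t$ are bounded, and $dV_t\le C\theta^n$. This function vanishes at $t=s$. Adding the estimates on the intervals $J_j$ gives
\[
\int_U(q_\lambda-K)_+\,dV_t\le e^{C_0T}\int_s^T\int_{\{q>\lambda\}}\mathsf b^2\,dV_r\,dr .
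\]
As $\lambda\to\infty$, the right side tends to zero and the left side increases to $\int(q-K)_+dV_t$.
\end{proof}

\begin{theorem}[Lipschitz estimate]\label{thm:Lip}
For $s\le t\le T$ we have $\sup_U|\nabla H_{st}f|_{g_t}\le\sup_U|\nabla f|_{g_s}$.
\end{theorem}

\begin{proof}
Let $v$ be as in Lemma \ref{lem:half}. The triple
\[
(q,\mathsf a,\mathsf b)=\big(|v|^2,\ |\partial v|,\ |\db v|\big)
\]
satisfies the hypotheses of Lemma \ref{lem:log}. So $v$ is bounded, and $v=H_{st}f$ by Lemma \ref{lem:BM}. In particular $v$ is real. Next take
\[
(q,\mathsf a,\mathsf b)=\big(|\db v|^2,\ |\nabla^{1,0}\db v|,\ |\nabla^{0,1}\db v|\big).
\]
The first relation in \eqref{ab} is the classical Bochner formula along the K\"ahler--Ricci flow. The second follows from $\partial q=\langle\nabla^{1,0}\db v,\db v\rangle+\langle\db v,\nabla^{0,1}\db v\rangle$. The integrability conditions are \eqref{half}. Since $q=|\nabla v|^2$, Lemma \ref{lem:log} proves the theorem.
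\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Bochner}]
Theorem \ref{thm:Lip} holds on any set $U$ on which the flow is given. To see this, choose the affine set $U'$ of Lemma \ref{lem:MMP} inside $U$. By Lemma \ref{lem:BM} the two heat flows agree on $U'$, and the bound extends to $U$ by continuity.

The rest follows the smooth case \cite{HN18a,Ken19}. Apply downward induction to \eqref{recursion}. Derivatives in $x_1,\dots,x_l$ commute with the heat flow, so they stay bounded. The gradient in the last variable stays bounded by Theorem \ref{thm:Lip}. Hence all $f_\tau$ and $f^l$ have uniformly bounded gradients. For $\tau\in[\tau_l,\tau_{l+1}]$ with $\tau\ge\sigma$,
\[
\np_\sigma F_\tau=\sum_{j\le l,\ \tau_j\ge\sigma}\Pi_{\tau_j}\nabla^{(j)}f_\tau+\Pi_\tau\nabla^{(l+1)}f_\tau .
\]
The terms of the sum are local martingales because $\nabla^{(j)}f_\tau$ is caloric in the last variable. The final term is one by \eqref{local}. The expressions match at the times $\tau_l$, and $\np_\sigma F_\tau=\np_\sigma F$ for $\tau\ge\tau_k$. Thus $\np_\sigma F_\tau$ is a bounded continuous local martingale on $[\sigma,t]$, with
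\[
d(\np_\sigma F_\tau)=\langle\np_\tau\np_\sigma F_\tau,dW_\tau\rangle .
\]
It is therefore a martingale, which is \eqref{commute}. The It\^o isometry gives \eqref{Bochner}.
\end{proof}

\section{Applications of the Bochner Formula through Singularities}

By Lemma \ref{lem:basic}, if there is an algebraic flow on $[0,T]$, then $\pi^*\alpha_T=P_T+N_T$ is big. So $T<T_*$, and the Song--Tian flow exists on $[0,T]$.

\subsection{Proof of the Estimates on Path Space}

\begin{proof}[Proof of Theorem \ref{thm:char}, first part]
(W7)$\implies$(W8): This follows from Lemma \ref{lem:MMP} and Proposition \ref{prop:comp}.

\smallskip
(W8)$\implies$(W2), (W3): This is Theorem \ref{thm:Bochner}, together with Jensen's inequality.

\smallskip
(W8)$\implies$(W4): We use the argument of \cite{CHL97}. Let $G=F^2+\eps$. By \eqref{rep} and \eqref{commute}, $dG_\sigma=\langle\E[2F\np_\sigma F\,|\,\Sigma_\sigma],dW_\sigma\rangle$. It\^o's formula and the Cauchy--Schwarz inequality give
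\[
\E\big[G_{\tau'}\log G_{\tau'}-G_\tau\log G_\tau\big]=\E\int_\tau^{\tau'}\frac{\big|\E[2F\np_\sigma F\,|\,\Sigma_\sigma]\big|^2}{G_\sigma}\,d\sigma\le4\,\E\int_\tau^{\tau'}|\np_\sigma F|^2\,d\sigma .
\]
Now let $\eps\to0$.

\smallskip
(W3)$\implies$(W1): Take $\sigma=0$ and compare $\tau=0$ with $\tau=t$.

\smallskip
(W4)$\implies$(W5): Apply (W4) to $1+\eps F$ and expand to second order.

\smallskip
Each of (W1), (W2), (W5) implies (W6): Take $F=f(X_{t-s})$. For (W1), use the Cauchy--Schwarz inequality. For (W2), put $\sigma=\tau=0$. For (W5), put $\tau=0$; by \eqref{rep} the left side is $2\E\int_0^{\tau'}|\np_rF_r|^2dr$. Divide by $\tau'$, let $\tau'\to0$ and use Fatou's lemma.
\end{proof}

\subsection{Converse Implications}

It remains to prove (W6)$\implies$(W7). In this subsection $\omega_t$ is an arbitrary algebraic flow satisfying (W6). The idea is that local holomorphic coordinates on $Y$ are caloric. A local gradient estimate for them bounds $\omega_t$ from below, and by \eqref{volume} this is impossible along a component of $N_t$. The difficulty is to localize, since smooth functions on $Y$ are not known to have bounded gradient. We build the cutoff functions from the heat flow instead.

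The first step is the usual reverse Poincar\'e inequality; compare \cite[Section 4.7]{BGL14}.

\begin{lemma}[Reverse Poincar\'e inequality]\label{lem:RP}
For bounded Borel $f$ and $s<t$,
\[
|\nabla H_{st}f|^2\le\frac{H_{st}(f^2)}{2(t-s)} .
\]
\end{lemma}

\begin{proof}
Fix $r\in(s,t)$ and put $v_r=H_{sr}f$. Applying (W6) to $\chi_k^Dv_r$ gives
\[
|\nabla H_{rt}(\chi_k^Dv_r)|\le\big(H_{rt}|\nabla v_r|^2\big)^{1/2}+\|f\|_\infty\big(H_{rt}|\nabla\chi_k^D|^2\big)^{1/2}.
\]
The left side converges locally uniformly to $|\nabla v_t|$. The last term tends to zero in $L^2(dV_t)$, by \eqref{L1} and Lemma \ref{lem:cutoff}. So $|\nabla v_t|^2\le H_{rt}|\nabla v_r|^2$ almost everywhere. It\^o's formula gives $2\int_s^tH_{rt}|\nabla v_r|^2\,dr\le H_{st}(f^2)$. This proves the claim almost everywhere, and hence everywhere by continuity.
\end{proof}

\begin{lemma}[Local gradient estimate]\label{lem:local}
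Let $s<t_0$, let $B\subset U$ be a Borel set, and put $\varrho(\cdot,t)=H_{st}\mathbf 1_B$. Let $z$ be a bounded real caloric function on $\{\varrho>\frac14\}\subset U\times(s,t_0]$. Then $|\nabla z|(\cdot,t_0)$ is bounded on $\{\varrho(\cdot,t_0)\ge\frac34\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:RP}, $|\nabla\varrho|$ is bounded for $t\ge s'=\frac12(s+t_0)$. Products of functions of $\varrho$ and of $t$ therefore give cutoffs $\eta_1,\eta_2,\eta_3$ with the following properties. They are supported in $\{\varrho>\frac14,\ t>s'\}$, they equal $1$ on $\{\varrho\ge\frac12\}$ for $t$ near $t_0$, we have $\eta_{j+1}=1$ near the support of $\eta_j$, and $|\nabla\eta_j|+|\Box\eta_j|\le C$. Put $v_j=\eta_jz$ and $f_j=\Box v_j$. Then
\begin{equation}\label{fj}
|f_j|\le C\big(1+|\nabla v_{j+1}|\big)\quad(j=1,2),\qquad\Box(v_3^2)\le C-\tfrac12|\nabla v_3|^2 .
\end{equation}
By the second inequality, $\E\int|\nabla v_3|^2\,d\tau\le C$ along Brownian motion from any point. It\^o's formula then gives $v_j(\cdot,t)=\int_s^tH_{rt}f_j(\cdot,r)\,dr$ for $j=1,2$.

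Fix $x$ with $\varrho(x,t_0)\ge\frac34$. For $t<t_0$, let $\nu_t$ be the law of $X_{t_0-t}$ under $\Prob_{(x,t_0)}$. It has a positive continuous density. Write $\|\cdot\|_t$ for the norm of $L^2(\nu_t)$. Truncate $f_j$ at height $\pm k$ in the integral formula for $v_j$. The resulting functions converge boundedly to $v_j(\cdot,t)$. By Lemma \ref{lem:RP}, their gradients are bounded by
\[
\Gamma=\int_s^t(t-r)^{-1/2}\big(H_{rt}f_j^2\big)^{1/2}\,dr .
\]
Lower semicontinuity and Minkowski's inequality give
\[
\|\nabla v_j\|_t\le\|\Gamma\|_t\le C\int_s^t(t-r)^{-1/2}\big(1+\|\nabla v_{j+1}\|_r\big)\,dr .
\]
The kernel lies in $L^{4/3}$, and $r\mapsto\|\nabla v_3\|_r$ is bounded in $L^2$. By Young's inequality, $\|\nabla v_2\|_r$ is bounded in $L^4$. By H\"older's inequality, $\|\nabla v_1\|_t\le C$ for all $t<t_0$. No constant depends on $x$. Letting $t\uparrow t_0$ and using Fatou's lemma gives $|\nabla z|(x,t_0)\le C$.
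\end{proof}

We need two facts about a nef and big class $P$ on a compact K\"ahler manifold. Let $\mathrm{Null}(P)$ be the union of the positive-dimensional irreducible subvarieties $V$ with $P^{\dim V}\cdot V=0$.
\begin{description}[font=\mdseries]
\item[(F1)] $\mathrm{Null}(P)$ is a proper analytic subset, and $P$ contains a K\"ahler current with analytic singularities exactly along it \cite{CT15}, \cite[Theorem 3.17]{Bou04}.
\item[(F2)] If a positive current in $P$ has bounded potentials and its Monge--Amp\`ere measure has bounded density, then its potentials are continuous off $\mathrm{Null}(P)$ \cite[Theorem D]{DDG14}.
\end{description}

\begin{proposition}[Visible divisors]\label{prop:visible}
Suppose the $a_i$ are affine near $t_0\in(0,T)$, and $D_1$ is visible at time $t_0$. Then $a_1(t_0)=0$ and $k_1=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: A supersolution.} Let $P=P_{t_0}$. The current $\omega_{t_0}$ has bounded potentials and is K\"ahler on $U$, so every subvariety meeting $U$ has positive volume. Hence
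\[
\mathrm{Null}(P)\subset\mathrm{Null}(P|_{D_1})\cup\bigcup_{i\ne1}D_i .
\]
Since $P|_{D_1}$ is nef and big, this set does not contain $D_1$, by (F1) on $D_1$. Take the potential given by (F1) on $Y$ and add small multiples of $\ell_i$ for $i\ne1$. We obtain a function $\rho$, bounded above, with $\theta_{t_0}+\ddb\rho\ge2c\theta$. It is smooth off an analytic set $S\subset D$ and tends to $-\infty$ at $S$. The set $S$ contains $\mathrm{Null}(P)$ and all $D_i$ with $i\ne1$, but it does not contain $D_1$.

By (F2), $\Psi=u_{t_0}-\rho$ is a continuous map $Y\to(-\infty,+\infty]$. Let $p$ be a minimum point of $\Psi|_D$; then $p\in D_1\setminus S$. Subtract from $\rho$ a small smooth nonnegative function vanishing only at $p$, and decrease $c$. Then $p$ is the only minimum point of $\Psi|_D$.

Choose a short interval $I=[t_1,t_0]$ on which $\theta_t+\ddb\rho\ge c\theta$ and, by Lemma \ref{lem:basic}, $|\dot u|\le C$. On $U\times I$,
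\[
\Box(u-\rho)=\dot u-n+\tr_\omega(\theta_t+\ddb\rho)\ge c\,\tr_\omega\theta-C .
\]
The function $u-\rho$ is bounded below. So It\^o's formula and Fatou's lemma give, for $s<t$ in $I$,
\begin{equation}\label{super}
\E_{(x,t)}\big[\Psi(X_{t-s})\big]+c\,\E_{(x,t)}\int_0^{t-s}\tr_\omega\theta\,d\tau\le\Psi(x)+C(t_0-s).
\end{equation}
Choose holomorphic coordinates $z$ centered at $p$, scaled so that the coordinate ball $B_2$ is relatively compact in the chart and in $Y\setminus S$.

\emph{Step 2: Brownian motion from far away rarely comes near $p$.} Let $\phi\le0$ be smooth on $Y\setminus\{p\}$ and equal to $\log|z|^2$ near $p$. Then $\ddb\phi\ge-C\theta$, so $\Delta\phi\ge-C\tr_\omega\theta$. Start Brownian motion at a point of $(\partial B_1\cap U)\times I$, and stop it when it reaches $\overline{B_\delta}$ or time $t_1$. Since $\Psi$ is bounded on $\partial B_1$, It\^o's formula and \eqref{super} bound the expectation of $-\phi$ at the stopped position by a constant. So the probability of reaching $\overline{B_\delta}$ is at most $C/|\log\delta|$. By the strong Markov property, the same holds for all starting points outside $B_1$. Fix $\delta$ so that this bound is at most $\frac14$. For every $s\in[t_1,t_0)$, the function $\varrho=H_{st}\mathbf 1_{B_\delta\cap U}$ then satisfies
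\begin{equation}\label{far}
\varrho\le\tfrac14\qquad\text{on }(U\setminus B_1)\times(s,t_0].
\end{equation}

\emph{Step 3: Brownian motion from near $p$ usually stays near $p$.} There is $\gamma>0$ with $\Psi\ge\Psi(p)+\gamma$ on $D\setminus B_\delta$. Choose open sets $D\subset O'\Subset O$ such that
\[
\Psi\ge\Psi(p)-\tfrac\gamma{32}\ \text{ on }O,\qquad\Psi\ge\Psi(p)+\tfrac\gamma2\ \text{ on }O\setminus B_\delta .
\]
Let $O_p\subset O'$ be a neighborhood of $p$ on which $\Psi\le\Psi(p)+\frac\gamma{32}$. For Brownian motion from $(x,t_0)$ with $x\in O_p\cap U$, put
\[
p_1=\Prob[X_{t_0-s}\in O\setminus B_\delta],\qquad p_2=\Prob[X_{t_0-s}\notin O].
\]
To leave $O$, the path must cross $\overline O\setminus O'$. This is a compact subset of $U$, where the flow is smooth. So $p_2\to0$ as $s\uparrow t_0$, uniformly in $x$. By \eqref{super},
\[
\tfrac\gamma2\,p_1\le\tfrac\gamma{16}+Cp_2+C(t_0-s).
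\]
Fix $s$ so close to $t_0$ that $p_1+p_2\le\frac14$. Then
\begin{equation}\label{near}
\varrho(\cdot,t_0)\ge\tfrac34\qquad\text{on }O_p\cap U .
\end{equation}

\emph{Step 4: Conclusion.} The real and imaginary parts of $z_1,\dots,z_n$ are pluriharmonic and independent of time. By \eqref{far}, they are bounded caloric functions on $\{\varrho>\frac14\}$. Lemma \ref{lem:local} and \eqref{near} give $\tr_{\omega_{t_0}}\theta\le C$ on $O_p\cap U$. Hence $\omega_{t_0}^n\ge c\,\theta^n$ there. Since $p\in D_1$, comparison with \eqref{volume} shows $k_1+a_1(t_0)/t_0\le0$. Both terms are nonnegative, so both vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}, second part]
(W6)$\implies$(W7): By Proposition \ref{prop:visible}, every term of $P_t^{n-1}\cdot N_t=\sum a_i(t)\,P_t^{n-1}\cdot D_i$ vanishes for all but finitely many $t$. By continuity the sum vanishes for all $t$.
\end{proof}

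\subsection{Proof of Existence and Uniqueness of Weak Solutions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $T<T_*$ the Song--Tian flow exists by Section \ref{sec:ST}, and it satisfies \eqref{HN} by Theorem \ref{thm:char}. Conversely, suppose an algebraic flow satisfies \eqref{HN} at almost every base point. Taking $F=f(X_{t-s})$ gives the inequality in (W6) almost everywhere, and hence everywhere by continuity. By Theorem \ref{thm:char} the flow is the Song--Tian flow.

We saw at the beginning of this section that there is no algebraic flow for $T\ge T_*$. Finally, $T_*=\infty$ if and only if $K_M$ is pseudoeffective. By \cite{BDPP13}, this holds if and only if $M$ is not uniruled.
\end{proof}

\begin{thebibliography}{BCHM10}\small

\bibitem[ADLO14]{ADLO14} W. Arendt, D. Dier, H. Laasri and E. M. Ouhabaz. Maximal regularity for evolution equations governed by non-autonomous forms. \emph{Adv. Differential Equations} 19 (2014).

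\bibitem[BGL14]{BGL14} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem[Bam20]{Bam20} R. Bamler. Structure theory of non-collapsed limits of Ricci flows. arXiv:2009.03243.

\bibitem[BK22]{BK22} R. Bamler and B. Kleiner. Uniqueness and stability of Ricci flow through singularities. \emph{Acta Math.} 228 (2022).

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon and J. McKernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem[Bou04]{Bou04} S. Boucksom. Divisorial Zariski decompositions on compact complex manifolds. \emph{Ann. Sci. \'Ecole Norm. Sup.} 37 (2004).

\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell. The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension. \emph{J. Algebraic Geom.} 22 (2013).

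\bibitem[BG13]{BG13} S. Boucksom and V. Guedj. Regularizing properties of the K\"ahler--Ricci flow. In \emph{An Introduction to the K\"ahler--Ricci Flow}, Lecture Notes in Math. 2086, Springer, 2013.

\bibitem[CHL97]{CHL97} M. Capitaine, E. Hsu and M. Ledoux. Martingale representation and a simple proof of logarithmic Sobolev inequalities on path spaces. \emph{Electron. Comm. Probab.} 2 (1997).

\bibitem[CHL26]{CHL26} L. Chen, M. Hallgren and L. Lavoyer. K\"ahler--Ricci tangent flows in the analytic minimal model program. arXiv:2608.19152.

\bibitem[CH21]{CH21} B. Choi and R. Haslhofer. Ricci limit flows and weak solutions. arXiv:2108.02944.

\bibitem[CT15]{CT15} T. Collins and V. Tosatti. K\"ahler currents and null loci. \emph{Invent. Math.} 202 (2015).

\bibitem[Dem]{Dem} J.-P. Demailly. \emph{Complex Analytic and Differential Geometry}. Online book.

\bibitem[DDG+14]{DDG14} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko{\l}odziej and A. Zeriahi. H\"older continuous solutions to Monge--Amp\`ere equations. \emph{J. Eur. Math. Soc.} 16 (2014).

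\bibitem[DP10]{DP10} J.-P. Demailly and N. Pali. Degenerate complex Monge--Amp\`ere equations over compact K\"ahler manifolds. \emph{Internat. J. Math.} 21 (2010).

\bibitem[EGZ08]{EGZ08} P. Eyssidieux, V. Guedj and A. Zeriahi. A priori $L^\infty$-estimates for degenerate complex Monge--Amp\`ere equations. \emph{Int. Math. Res. Not.} (2008).

\bibitem[GSS26]{GSS26} B. Guo, J. Song and J. Sturm. Ricci entropy, RCD structures and K\"ahler spaces. arXiv:2609.28986.

\bibitem[HN18a]{HN18a} R. Haslhofer and A. Naber. Characterizations of the Ricci flow. \emph{J. Eur. Math. Soc.} 20 (2018).

\bibitem[HN18b]{HN18b} R. Haslhofer and A. Naber. Ricci curvature and Bochner formulas for martingales. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem[H\"or65]{Hor65} L. H\"ormander. $L^2$ estimates and existence theorems for the $\db$ operator. \emph{Acta Math.} 113 (1965).

\bibitem[JS26]{JS26} W. Jian and J. Song. Type I estimates for the K\"ahler--Ricci flow II. arXiv:2610.22941.

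\bibitem[Ken19]{Ken19} C. Kennedy. A Bochner formula on path space for the Ricci flow. arXiv preprint, September 2019.

\bibitem[KL17]{KL17} B. Kleiner and J. Lott. Singular Ricci flows I. \emph{Acta Math.} 219 (2017).

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori. \emph{Birational Geometry of Algebraic Varieties}. Cambridge University Press, 1998.

\bibitem[Laz04]{Laz04} R. Lazarsfeld. \emph{Positivity in Algebraic Geometry II}. Springer, 2004.

\bibitem[MM07]{MM07} X. Ma and G. Marinescu. \emph{Holomorphic Morse Inequalities and Bergman Kernels}. Birkh\"auser, 2007.

\bibitem[Nab13]{Nab13} A. Naber. Characterizations of bounded Ricci curvature on smooth and nonsmooth spaces. arXiv:1306.6512.

\bibitem[ST17]{ST17} J. Song and G. Tian. The K\"ahler--Ricci flow through singularities. \emph{Invent. Math.} 207 (2017).

\bibitem[Sz\'e24]{Sze24} G. Sz\'ekelyhidi. Singular K\"ahler--Einstein metrics and RCD spaces. arXiv:2408.10747.

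\bibitem[TZ06]{TZ06} G. Tian and Z. Zhang. On the K\"ahler--Ricci flow on projective manifolds of general type. \emph{Chinese Ann. Math. Ser. B} 27 (2006).

\bibitem[Tsu88]{Tsu88} H. Tsuji. Existence and degeneration of K\"ahler--Einstein metrics on minimal algebraic varieties of general type. \emph{Math. Ann.} 281 (1988).

\end{thebibliography}

\end{document}
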